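\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hck}{Hck}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cyc}{Cyc}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\IA}{\mathbb A}
\newcommand{\IC}{\mathbb C}
\newcommand{\IF}{\mathbb F}
\newcommand{\IG}{\mathbb G}
\newcommand{\IL}{\mathbb L}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\IS}{\mathbb S}
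\newcommand{\IZ}{\mathbb Z}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Tt}{\mathcal T}
\newcommand{\bfJ}{\mathbf J}
\newcommand{\bfa}{\mathbf a}
\newcommand{\bfb}{\mathbf b}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\bas}{\mathrm{bas}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\Tate}{\mathrm{Tate}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[A Hodge index theorem on splitting models]{A Hodge index theorem for cycles on splitting models of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rank and signature of the intersection form on the components of a middle-dimensional basic locus, in the special fiber of a splitting model of a PEL type Shimura variety. This is done on every automorphic isotypic component, with no genericity condition on the Satake parameter. On tempered components the form is semidefinite, with the sign predicted by the Hodge standard conjecture. At strongly general tempered parameters we compute the localized Chow groups and higher Chow groups, and for unitary groups in two variables we find the exact kernel of the cycle class map. This strengthens the main theorem of van den Hove, and that of Xiao--Zhu in the PEL case of good reduction.
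\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Few varieties over finite fields come with a systematic supply of algebraic cycles of middle dimension. Special fibers of Shimura varieties often do, namely the irreducible components of the basic locus. After the examples of \cite{TX,HTX}, Xiao--Zhu \cite{XZ} studied these cycles at primes of good reduction, and van den Hove \cite{vdH} extended their theory to ramified primes by means of splitting models. The main theorem of \cite{vdH} says that the cycle class map is injective on an isotypic component whose Satake parameter is general. For certain compact unitary Shimura varieties, it also says that the image contains all Tate classes when the parameters are strongly general.

These results rest on the determinant of the intersection matrix \cite{XZ2}. The determinant gives little information where it vanishes, and it does not determine the signature. The goal of this paper is to find the intersection form itself, up to isometry, at every Satake parameter. A second goal is to pass from cohomology to Chow groups.

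\subsection{The main theorems}

Let $p$ be an odd prime. Throughout the paper we keep the hypotheses of \cite[Theorem 1.1]{vdH}. Thus $(\IG,\mathbb X)$ comes from an integral PEL datum as in \cite[Notation 2.1]{vdH}, with Hodge cocharacter $\mu$. The group $G=\IG_{\IQ_p}$ is essentially unramified with connected center, the level $K=K_pK^p$ is very special at $p$ and small away from $p$, and the basic element of $B(G,\mu^*)$ is very special.

Let $X/\overline{\IF}_p$ be the special fiber of the splitting model. It is smooth of even dimension $d$, and its basic locus $X_{\bas}$ is proper of pure dimension $d/2$. The complex vector space $\Cyc(X_{\bas})$ with basis the irreducible components of $X_{\bas}$ carries the Hermitian form
\[\langle y,y'\rangle=(-1)^{d/2}\,(y\cdot\overline{y'}).\]
The basic locus is uniformized by an inner form $\IG'$ of $\IG$ which is compact modulo center at infinity. This gives a decomposition
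\begin{equation}\label{decomp}\Cyc(X_{\bas})=\bigoplus_{\pi_f}\Cyc[\pi_f],\end{equation}
indexed by the irreducible constituents $\pi_f=\pi_p\otimes\pi_f^p$ of $C^\infty(\IG'(\IQ)\backslash\IG'(\IA_f))$; cf.~\S\ref{subsec:local form}.

Fix $\pi_f$ with $\Cyc[\pi_f]\neq0$. We can represent the basic element by a central cocharacter $\tau^*$ in such a way that $\pi_p$ is $K_p$-spherical for the resulting isomorphism $\IG'(\IQ_p)\cong G(\IQ_p)$. Let $n(\pi_f)$ be the dimension of the $\pi_f$-isotypic part of $C(\IG'(\IQ)\backslash\IG'(\IA_f)/K)$. Let $H=\widehat G^I$ be the inertia invariants of the dual group, $s\in H\sigma$ the semisimple Satake parameter of $\pi_p$, and $S\subseteq H$ its centralizer. Put $V=V_\mu\otimes V_\tau^{-1}$, where $V_\mu$ is the restriction to $H$ of the $\widehat G$-representation of highest weight $\mu$.

Write $s=s_c\exp(x)$ as the product of its elliptic and hyperbolic parts. As $\pi_p$ is unitary, some $w\in H$ commutes with $s_c$ and satisfies $\Ad(w)x=-x$. It acts on $V^S$ by an involution which does not depend on the choice of $w$. We denote the eigenspaces by $V^{S,+}$ and $V^{S,-}$. If $\pi_p$ is tempered, then $x=0$ and $V^{S,-}=0$.

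\begin{thm}\label{main}
The decomposition \eqref{decomp} is orthogonal. For every $\pi_f$ occurring in it, the form $\langle\,,\rangle$ on $\Cyc[\pi_f]$ has exactly $n(\pi_f)\dim V^{S,+}$ positive and $n(\pi_f)\dim V^{S,-}$ negative eigenvalues. In particular:
\begin{enumerate}
\item The intersection form on $\Cyc[\pi_f]$ has rank $n(\pi_f)\dim V^S$, and the cycle class map has at least this rank on $\Cyc[\pi_f]$.
\item If $\pi_p$ is tempered, then $(-1)^{d/2}(y\cdot\overline y)\geq0$ for all $y\in\Cyc[\pi_f]$.
\end{enumerate}
\end{thm}

For generic $s$, the space $V^S$ has the same dimension as the Tate subspace $V_\mu^{\Tate}$ of \cite{vdH}, and (1) becomes the injectivity of the cycle class map. Part (2) is the inequality in Grothendieck's Hodge standard conjecture. In positive characteristic that conjecture is known in few cases beyond surfaces; see \cite{Anc} and the preprint \cite{OAI} for abelian varieties, and \cite{Har} for Hermitian varieties.

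\begin{ex}
Let $G=\IG_m\times\Res_{F/\IQ_p}\GL_2$ and $d=2r>0$, and let $\alpha,\beta$ be the Satake eigenvalues of $\pi_p$. Up to the factor $n(\pi_f)$, the form is positive definite of rank $\binom{2r}{r}$ if $|\alpha|=|\beta|$ and $\alpha\ne\beta$. It has the same rank and signature $0$ if $|\alpha|\neq|\beta|$. If $\alpha=\beta$, it is positive semidefinite of rank $\frac1{r+1}\binom{2r}{r}$.
\end{ex}

On the Rapoport--Zink space, the inequality is strict and needs no hypothesis.

\begin{cor}\label{cor RZ}
For any finite set of irreducible components of the basic splitting Rapoport--Zink space, $(-1)^{d/2}$ times their intersection matrix in its special fiber is positive definite.
\end{cor}

Next, we turn to Chow groups, always with complex coefficients. Assume $X$ is proper. The ring $\bfJ=\IC[H\sigma]^H$, which is isomorphic to the spherical Hecke algebra, acts on the motive of $X$ by \cite[Theorem 8.1]{vdH}, and hence on the groups $\CH^j(X,n)$. Let $s\in\widehat T^I\sigma$, with maximal ideal $\mathfrak m\subset\bfJ$. We call $s$ \emph{tempered} if it is elliptic. We call it \emph{strongly general} if every vector of $V_\mu$ that is fixed by a positive power of $s$ lying in $H$ belongs to $V_\mu^{\Tate}$. By \cite[Lemma 9.13]{vdH}, the parameters allowed in \cite[Theorem 1.1(3)]{vdH} have this property.

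\begin{thm}\label{Chow}
Assume that $X$ is proper.
\begin{enumerate}
\item If $s$ is tempered, then $\CH^j(X,n)_{\mathfrak m}=0$ for all $j\ne d/2$ and all $n$.
\item If $s$ is strongly general, then $\CH^{d/2}(X,n)_{\mathfrak m}=0$ for $n>0$. The eigenspace $\CH^{d/2}(X)[\mathfrak m]$ is spanned by cycles supported on $X_{\bas}$. It maps isomorphically onto $\CH^{d/2}(X)_{\mathfrak m}$, and onto the space of Tate classes in $\mathrm H^d(X,\overline\IQ_\ell(d/2))_{\mathfrak m}$. The form $\langle\,,\rangle$ is nondegenerate on it, and positive definite if $s$ is also tempered.
\end{enumerate}
\end{thm}

So the conjectures of Tate, Beilinson and Parshin, and the Hodge standard conjecture, hold for $X$ after localizing at a tempered strongly general parameter.

One would like the lower bound in Theorem \ref{main}(1) to be the exact rank of the cycle class map. For surfaces this follows from the classical Hodge index theorem, as Tian--Xiao observed for Hilbert modular surfaces \cite[\S1]{TX}. We prove it in every dimension for unitary groups in two variables, even modulo rational equivalence.

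\begin{thm}\label{kernel}
Assume that $X$ is proper, that $\IG$ is a unitary similitude group in two variables for a CM extension $F/F^+$, and that all places of $F^+$ above $p$ split in $F$. Then the following are equivalent for $y\in\Cyc(X_{\bas})$: it is rationally trivial on $X$; it is homologically trivial on $X$; it is orthogonal to $\Cyc(X_{\bas})$. In particular, the cycle class map has rank exactly $n(\pi_f)\dim V^S$ on every $\Cyc[\pi_f]$.
\end{thm}

\begin{rmk}
Let us state what is not proved here.
\begin{enumerate}
\item We do not know Theorem \ref{kernel} for other groups. We also do not construct the further cycles which the Tate conjecture predicts when $s$ is not strongly general.
\item The action of $\bfJ$ in Theorem \ref{Chow} is conjectured to be the usual Hecke action \cite[Remark 8.3]{vdH}. This is known on $\ell$-adic cohomology for unramified groups \cite{Wu}. We neither prove nor use this conjecture. The statements of Theorems \ref{main} and \ref{kernel} and of Corollary \ref{cor RZ} do not involve this action.
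\end{enumerate}
\end{rmk}

\subsection{Positivity and the Satake category}

The functor of \cite{XZ,vdH} turns equivariant functions $H\sigma\to V$, and also equivariant functions $H\sigma\to V^*$, into cycles. Intersection numbers are then given by the pairing between $V$ and $V^*$. We show that both constructions are bijections onto the same space of cycles. Comparing them gives an antilinear isomorphism between the two spaces of functions. A compact form of $H$ gives another one, and the two differ by an operator $Q$.

The operator $Q$ is self-adjoint, and triangular for the Peter--Weyl decomposition. Hence it is block diagonal and commutes with the Laplacian, which forces it to be constant along a maximal torus. Its diagonal blocks are positive because of Hodge--Riemann relations on convolution varieties. This last step adapts an argument of de Cataldo--Migliorini \cite{dCM} to the Witt vector affine Grassmannian. (The Jacquet--Langlands maps have since been extended to arbitrary level in \cite{vHS}. That construction is $\ell$-adic, and we need the motivic one in order to speak of signs and of Chow groups.)

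\subsection{Outline}

In \S\ref{sec:recall} we state the results we use from \cite{vdH}. The Hodge--Riemann relations are proved in \S\ref{sec:HR}, and in \S\ref{sec:cycles} we find the leading terms of the correspondences between moduli of local shtukas. Theorem \ref{main} and Corollary \ref{cor RZ} are proved in \S\ref{sec:form}, and Theorems \ref{Chow} and \ref{kernel} in \S\ref{sec:Chow}.

\subsection{Notation}

All geometry takes place over $k=\overline\IF_p$. Motives have rational coefficients, and we extend scalars to $\IR$ or $\IC$ on groups of morphisms. We fix $\ell\ne p$ and an isomorphism $\IC\cong\overline\IQ_\ell$. The fundamental class of a perfect scheme is defined up to a power of $p$, so its positive multiples are well defined.

Let $T_H=\widehat T^I$, with character group $\Lambda=X_*(T)_I$ and dominant part $\Lambda^+$. The derived group $H_{\der}$ is connected and simply connected, and $H=H_{\der}T_H$ \cite[proof of Proposition 9.11]{vdH}. Its simple factors are of classical type. Fix $m\ge1$ such that $\sigma^m$ acts trivially on $H$ and $X$ is defined over $\IF_q$, with $q=p^m$. We view $H\sigma$ as a coset in $H\rtimes\IZ/m$. Choose a maximal compact subgroup $H_c\rtimes\IZ/m$ containing $\sigma$ and the maximal compact subgroup $T_c$ of $T_H$, and let $\theta$ be the antiholomorphic involution fixing it. Integrals over $H_c\sigma$ use the Haar probability measure. Finally, we put $A=(T_H^\sigma)^\circ$ and $A_c=A\cap H_c$.

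\section{Recollections on motivic correspondences}\label{sec:recall}

We begin by recalling the constructions of \cite{vdH}, in the form in which they will be used.

\subsection{Vector bundles on the stack of parameters}

For representations $V_1,V_2$ of $H$, let $\Hom(\wt V_1,\wt V_2)$ be the $\bfJ$-module of regular maps $H\sigma\to\Hom(V_1,V_2)$ which are equivariant for conjugation by $H$.

\begin{lem}\label{evaluation}
Let $s\in H\sigma$ be semisimple with centralizer $S$. Then evaluation at $s$ maps $\Hom(\wt V_1,\wt V_2)$ onto $\Hom_S(V_1,V_2)$.
\end{lem}
\begin{proof}
The orbit $H/S$ of $s$ is closed, so $\IC[H\sigma]\to\IC[H/S]$ is surjective. Tensor with $\Hom(V_1,V_2)$ and take invariants under the reductive group $H$.
\end{proof}

Let $\sigma W$ denote the representation $W$ with $h$ acting through $\sigma^{-1}(h)$, so that $\sigma V_\nu\cong V_{\sigma\nu}$. For any representation $U$ there is the \emph{rotation} isomorphism
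\begin{equation}\label{rotation}R\colon\wt{\sigma W\otimes U}\to\wt{U\otimes W},\qquad R(g\sigma)(v\otimes u)=u\otimes\sigma^{-1}(g)^{-1}v.\end{equation}

\subsection{Moduli of local shtukas}

For a tuple $\lambda=(\lambda_1,\dots,\lambda_t)$ in $\Lambda^+$, let $\Gr_\lambda\subseteq\Gr_{\le\lambda}$ be the convolution Schubert cell and its closure, of dimension $d_\lambda$. Put $V_\lambda=\bigotimes V_{\lambda_i}$. We call $\lambda$ \emph{minuscule} if $\Gr_\lambda=\Gr_{\le\lambda}$; central entries are allowed. The splitting Schubert variety of $\mu$ is the convolution variety of a minuscule tuple, whose representation is $V_\mu$ \cite[Definition 5.9, Proposition 5.15]{vdH}. We denote this tuple by $\mu$ as well.

Let $\mathcal I_\lambda$ be the convolution of the intersection motives of the $\Gr_{\le\lambda_i}$, each shifted to be the constant motive in degree $0$ on the open cell. If $d_\kappa-d_\lambda=2n$, the motivic Satake equivalence \cite{vdH2} gives
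\[\Hom_H(V_\lambda,V_\kappa)=\Hom(\mathcal I_\lambda,\mathcal I_\kappa(n)[2n])\]
over $\IQ$, compatibly with composition and tensor products. By \cite[Proposition 5.18]{vdH}, the scheme $\Gr_{\le\lambda}\times_{\Gr}\Gr_{\le\kappa}$ has dimension at most $(d_\lambda+d_\kappa)/2$. Its components of this dimension, the \emph{Satake cycles}, form a basis of $\Hom_H(V_\lambda,V_\kappa)$. They all meet $\Gr_\lambda\times\Gr_\kappa$, by the dimension bound for smaller tuples.

Fundamental classes of the Schubert cells identify the Verdier dual of $\mathcal I_\lambda$ with $\mathcal I_\lambda(d_\lambda)[2d_\lambda]$. So every $a\colon V_\lambda\to V_\kappa$ has a \emph{transpose} $a^t\colon V_\kappa\to V_\lambda$. Transposition is an involution which reverses composition and commutes with tensor products; no signs occur, as all shifts are even. It sends the class of a Satake cycle to a positive multiple of the class of the same cycle.

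The Hecke stack $\Hck_\lambda$ classifies chains of modifications $\Ee_t\dashrightarrow\dots\dashrightarrow\Ee_0$ of types $\lambda_t,\dots,\lambda_1$. The stack $\Sht_\lambda$ classifies such chains together with an isomorphism $\Ee_0\cong{}^\sigma\Ee_t$. We write $\Sht_{\le\lambda}$ if the types are only bounded. The Hecke correspondence $\Sht_{\lambda|\kappa}$ classifies a point of $\Sht_{\le\lambda}$, a point of $\Sht_{\le\kappa}$, and an isomorphism $\beta$ between their isocrystals. Imposing that $\beta$ has type $\nu$, or type $\le\nu$, defines substacks $\Sht^\nu_{\lambda|\kappa}\subseteq\Sht^{\le\nu}_{\lambda|\kappa}$.

By a \emph{correspondence from $\lambda$ to $\kappa$} we mean a motivic correspondence between the pullbacks of the twisted products of intersection motives, with the twist $(n)[2n]$ above, supported on a finite union of the $\Sht^{\le\nu}_{\lambda|\kappa}$.

\begin{thm}[{\cite[Theorem 7.13]{vdH}}]\label{local functor}
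There is a $\IC$-linear functor $\IL$ which attaches to each element of $\Hom(\wt V_\lambda,\wt V_\kappa)$ a correspondence from $\lambda$ to $\kappa$, with the following properties.
\begin{enumerate}
\item For $a\in\Hom_H(V_\lambda,V_\kappa)$, the correspondence $\IL(a)$ is the pullback of the Satake correspondence of $a$ from the Hecke stacks.
\item For $W=V_\nu$ and $U=V_\lambda$, the correspondence $\IL(R)$ is given by an isomorphism of motives on the graph of the partial Frobenius $\Sht_{\le(\lambda,\nu)}\cong\Sht_{\le(\sigma\nu,\lambda)}$. Over the open strata it is a nonzero multiple of the fundamental class.
\end{enumerate}
\end{thm}

Here we use $p^{1/2}$ to replace $Hp^{-1}\sigma$ by $H\sigma$, as in \cite[\S9.2]{vdH}. We also use the proof of \cite[Proposition 7.9]{vdH} to work on the iterated stacks. Property (2) comes from the definition of $\IL$. Indeed, up to a scalar, $R$ is the image of $\mathrm{ev}\otimes\mathrm{id}$ under the map $\Xi_{W^*}$ of \cite[\S7.4]{vdH}. So $\IL(R)$ is a multiple of the composite of a unit, a partial Frobenius and an evaluation. The partial Frobenius commutes with Satake correspondences in the other legs, after which the unit and the evaluation cancel.

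\subsection{The basic locus}

Let $\mathcal M$ be the special fiber of the splitting Rapoport--Zink space of a basic point of $X$. It is a formally smooth formal scheme over $k$, with an action of $J=\IG'(\IQ_p)$. The perfection $Y$ of its reduced subscheme is the splitting affine Deligne--Lusztig variety. The completion of $X$ along $X_{\bas}$ is
\begin{equation}\label{uniformization}\IG'(\IQ)\backslash\mathcal M\times\IG'(\IA_f^p)/K^p,\end{equation}
see \cite[Chapter 6]{RZ} and \cite[Theorem 9.6, Remark 9.7]{vdH}. The irreducible components of $Y$ are perfectly projective of dimension $d/2$. They form $\dim V_\mu^{\Tate}$ orbits under $J$, and their stabilizers are very special \cite[Theorem 6.11, proof of Corollary 6.12]{vdH}.

Let $\Tt$ be the set of central $\tau\in\Lambda$ such that $p^{\tau^*}$ represents the basic class. It is nonempty. For $\tau\in\Tt$, it contains all central elements of $\tau+(\sigma-1)\Lambda$, and $V_\mu^{\Tate}$ is the sum of the weight spaces with weights in this coset \cite[Lemmas 6.2, 6.4, Proposition 6.5]{vdH}. Each $\tau\in\Tt$ identifies $J$ with $G(\IQ_p)$, up to an inner automorphism. Let $K_\tau\subset J$ correspond to $K_p$. Then $\Sht_{\tau|\mu}=K_\tau\backslash Y$ \cite[Example 7.5]{vdH}.

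Very special subgroups need not be conjugate even if the center is connected, as the unramified group $\mathrm U(2)$ shows. This is why we let $\tau$ vary.

\begin{lem}\label{all tau}
Every very special parahoric subgroup of $J$ is conjugate to some $K_\tau$.
\end{lem}
\begin{proof}
Fix a central representative $b$ of the basic class. Hyperspecial vertices of an unramified adjoint group are conjugate, so the given subgroup is conjugate to $K_p$ by an element of $G_{\mathrm{ad}}(\IQ_p)$. As the center is a torus, this element lifts to $g\in G(\breve\IQ_p)$. Then $g^{-1}b\sigma(g)$ is central, hence $\sigma$-conjugate within the center to some $p^{\tau^*}$. This $\tau$ works.
\end{proof}

Put $\mathcal A=C^\infty(\IG'(\IQ)\backslash\IG'(\IA_f)/K^p)$ and $C_\tau=\mathcal A^{K_\tau}$.

\begin{thm}[\cite{vdH}]\label{global functor}
Pulling back $\IL$ to the global Hecke correspondences defines a functor $M$ from the category with objects $\wt V_\mu$ and $\wt V_\tau$, $\tau\in\Tt$, to motives over $k$. It sends $\wt V_\mu$ to the compactly supported cohomological motive of $X$ twisted by $(d/2)[d]$, and $\wt V_\tau$ to the constant motive $C_\tau$. The ring $\bfJ$ acts on $C_\tau$ through the Satake isomorphism $\bfJ\cong C_c(K_\tau\backslash J/K_\tau)$.

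The same holds after adding objects $\wt V_{\mu'}$, for PEL data which agree with the given one over $\IA_f$ and for which $\mu'$ agrees with $\mu$ on $Z(\widehat G)^{\Gamma_{\IQ_p}}$.
\end{thm}

This is \cite[Theorem 8.1]{vdH}, applied to the correspondences of \cite[Theorem 4.7, Corollary 9.8]{vdH} as in the proof of \cite[Theorem 9.15]{vdH}, together with \cite[Theorem 7.20, Remark 8.3]{vdH}. The global correspondences parametrize $p$-power quasi-isogenies, and we take all base points in one $p$-power isogeny class, so that they can be composed.

Satake parameters are taken with respect to this isomorphism. We use the following standard facts \cite{Mac}. The involution of the Hecke algebra is $h^*(s)=\overline{h(\theta s)}$. The tempered spherical representations are those with parameter in $T_c\sigma$. The spherical Plancherel measure is absolutely continuous with respect to Haar measure on $T_c\sigma$.

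\section{Hodge--Riemann relations in the Satake category}\label{sec:HR}

In this section we show that transposition is positive, up to an explicit sign. The proof reduces to minuscule tuples, whose convolution varieties have the same Chow rings as products of flag varieties.

\begin{lem}\label{generation}
Every $V_\nu$, $\nu\in\Lambda^+$, is a direct summand of $V_\lambda$ for some minuscule tuple $\lambda$.
\end{lem}
\begin{proof}
The group $H_{\der}$ is simply connected of classical type, so the sum of its minuscule representations is faithful and self-dual. Hence every irreducible representation of $H_{\der}$ occurs in a tensor product of minuscule ones. Since $H=H_{\der}T_H$, these extend to $H$. Two extensions of an irreducible representation differ by a character, which we add to the tuple.
\end{proof}

\begin{lem}\label{HR}
There is a line bundle $L$ on $\Gr$, ample on every Schubert variety, with the following property. Let $\lambda$ be minuscule and $2i\le d_\lambda$, and let $0\neq y\in\CH^i(\Gr_\lambda)_{\IR}$ satisfy $L^{d_\lambda-2i+1}y=0$. Then $(-1)^i\deg(L^{d_\lambda-2i}y^2)>0$.
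\end{lem}
\begin{proof}
We may assume $G$ is adjoint. Over $k$, the affine Grassmannian is then a product of affine Grassmannians of split adjoint groups. Sending a torsor to its adjoint lattice is injective on points. Let $L$ be the pullback of the ample determinant bundle of \cite{BS} along this map.

Let $\mathsf G$ be the reductive quotient of the special fiber of the parahoric, and $\overline\Ee_j$ the $\mathsf G$-torsor on $\Gr_\lambda$ induced by $\Ee_j$. A modification $\Ee_j\dashrightarrow\Ee_{j-1}$ of minuscule type $\lambda_j$ is the same as a reduction of $\overline\Ee_{j-1}$ to a parabolic $\mathsf P_j$. It also gives a reduction of $\overline\Ee_j$ to the opposite parabolic, and both reductions induce the same torsor $\mathcal F_j$ under the common Levi. Indeed, this describes the image in $\mathsf G\times\mathsf G$ of the automorphism group of the standard modification.

So $\overline\Ee_j$ and $\overline\Ee_{j-1}$ have the same rational characteristic classes. These vanish in positive degree, since $\overline\Ee_0$ is trivial. By the Borel presentation, the characteristic classes of $\mathcal F_j$ therefore define a ring map $\CH^*(\mathsf G/\mathsf P_j)_{\IQ}\to\CH^*(\Gr_\lambda)_{\IQ}$. As $\Gr_\lambda$ is an iterated flag bundle, we obtain an isomorphism of rings
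\[\bigotimes_j\CH^*(\mathsf G/\mathsf P_j)_{\IQ}\cong\CH^*(\Gr_\lambda)_{\IQ},\]
which preserves the degree up to a positive factor.

Relative determinants are multiplicative, so $L=\sum_jL_j$ on $\Gr_\lambda$, where $L_j$ is pulled back from $\Hck_{\lambda_j}$. Rationally, $L_j$ is attached to $\mathcal F_j$ by a character. It thus lies in the $j$-th tensor factor, where it equals the ample class $L|_{\Gr_{\lambda_j}}$. The rational Chow ring and the ample cone of a flag variety do not depend on the base field. So the lemma follows from the Hodge--Riemann relations for the product of the corresponding complex flag varieties.
\end{proof}

The first paragraph of the next proof is the argument of \cite{dCM} for semismall maps.

\begin{prop}\label{positivity}
Let $\lambda,\kappa$ be arbitrary tuples with $d_\lambda\equiv d_\kappa\bmod2$. Then
\[(a,b)\mapsto(-1)^{(d_\lambda-d_\kappa)/2}\Tr(b^ta\mid V_\lambda)\]
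is a positive definite symmetric form on $\Hom_H(V_\lambda,V_\kappa)_{\IR}$.
\end{prop}
\begin{proof}
Put $a^\sharp=(-1)^{(d_\lambda-d_\kappa)/2}a^t$. This is again an involution which reverses composition and commutes with tensor products. We first claim that the scalar $f^\sharp f$ is positive for every $\nu\in\Lambda^+$ and every nonzero real $f\colon V_\nu\to V_\lambda$.
Suppose that $\lambda$ is minuscule, and put $2i=d_\lambda-d_\nu$. Let $y\in\CH^i(\Gr_\lambda)_{\IR}$ be the image under $f$ of the unit class of $\mathcal I_\nu$. It is nonzero as $f$ is a split injection. Since $f$ commutes with $L$, we have $L^{d_\nu+1}y=0$ and
\[\deg(L^{d_\nu}y^2)=(f^tf)\cdot\deg(L^{d_\nu}|_{\Gr_{\le\nu}}).\]
The last degree is positive, so the claim follows from Lemma \ref{HR}.

For general $\lambda$, use Lemma \ref{generation} to embed each $V_{\lambda_r}$ in the representation of a minuscule tuple, and let $\iota$ be the tensor product of these embeddings. By the minuscule case, $\iota^\sharp\iota$ is a positive scalar $c$, and $c\,f^\sharp f=(\iota f)^\sharp(\iota f)>0$. This proves the claim.

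By Gram--Schmidt, there are now maps $f_r\colon V_{\nu_r}\to V_\lambda$ with $f_r^\sharp f_{r'}=\delta_{rr'}$ and $\sum f_rf_r^\sharp=1$. Then $\Tr(b^\sharp a)=\sum_r\dim V_{\nu_r}\cdot(bf_r)^\sharp(af_r)$. This is symmetric in $a$ and $b$, and it is positive for $a=b\neq0$ by the claim for $\kappa$.
\end{proof}

\section{Cycles on Hecke correspondences of local shtukas}\label{sec:cycles}

Let $\lambda,\kappa$ be minuscule tuples with $d_\lambda\equiv d_\kappa\bmod2$. We will show that $\IL$ is triangular, with positive diagonal entries, for the Peter--Weyl decomposition on one side and the strata $\Sht^\nu_{\lambda|\kappa}$ on the other. The geometry is modelled on the construction of components of affine Deligne--Lusztig varieties in \cite[\S4.4]{XZ}.

For $\nu\in\Lambda^+$, put $\lambda\langle\nu\rangle=(\sigma\nu,\lambda,\nu^*)$. Let $\IS_\nu$ be the basis of $\Hom_H(V_{\lambda\langle\nu\rangle},V_\kappa)$ given by the Satake cycles. Let $u_\nu\colon V_\lambda\to V_{(\sigma\nu^*,\sigma\nu,\lambda)}$ be the class of the Satake cycle on which the two added modifications are mutually inverse and the others are unchanged. It is a multiple of $\mathrm{unit}\otimes\mathrm{id}$. Let $R_\nu$ be a scalar multiple of the rotation $\wt V_{(\sigma\nu^*,\sigma\nu,\lambda)}\to\wt V_{\lambda\langle\nu\rangle}$, chosen so that the multiple in Theorem \ref{local functor}(2) is positive. Put
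\[\Theta_\nu=R_\nu u_\nu\colon\wt V_\lambda\to\wt V_{\lambda\langle\nu\rangle},\qquad\Theta'_\nu=u_\nu^tR_\nu^{-1}\colon\wt V_{\lambda\langle\nu\rangle}\to\wt V_\lambda.\]
Identify the vector space $V_{\lambda\langle\nu\rangle}$ with $V_\lambda\otimes\End(V_\nu)$, and let $\rho_\nu(g)$ be the action of $\sigma^{-1}(g)$ on $V_\nu$. By \eqref{rotation} there are nonzero constants $\alpha,\alpha'$ with
\begin{equation}\label{Theta}\Theta_\nu(g\sigma)(v)=\alpha\,v\otimes\rho_\nu(g),\qquad\Theta'_\nu(g\sigma)(v\otimes E)=\alpha'\Tr(\rho_\nu(g)^{-1}E)\,v.\end{equation}
By the Peter--Weyl theorem, the elements $\bfa\Theta_\nu$, for $\nu\in\Lambda^+$ and $\bfa\in\IS_\nu$, form a basis of $\Hom(\wt V_\lambda,\wt V_\kappa)$. Likewise, the $\Theta'_\nu\bfa^t$ form a basis of $\Hom(\wt V_\kappa,\wt V_\lambda)$.

Dimensions and fundamental classes on $\Sht_{\lambda|\kappa}$ are taken on the finite type approximations of \cite[Remark 7.7]{vdH}, with dimensions normalized by $\dim\Sht_\lambda=d_\lambda$.

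\begin{prop}\label{leading}
\begin{enumerate}
\item The stack $\Sht^\nu_{\lambda|\kappa}$ has dimension at most $(d_\lambda+d_\kappa)/2$, and its components $\Gamma_{\bfa}$ of this dimension are indexed by $\bfa\in\IS_\nu$. As $\nu$ varies, the classes $[\Gamma_\bfa]$ of their closures form a basis of the correspondences from $\lambda$ to $\kappa$, and also of those from $\kappa$ to $\lambda$.
\item For $\bfa\in\IS_\nu$, each of $\IL(\bfa\Theta_\nu)$ and $\IL(\Theta'_\nu\bfa^t)$ is the sum of a positive multiple of $[\Gamma_\bfa]$ and a linear combination of the $[\Gamma_\bfb]$ with $\bfb\in\IS_{\nu'}$ and $\nu'<\nu$.
\end{enumerate}
In particular, $\IL$ maps $\Hom(\wt V_\lambda,\wt V_\kappa)$ bijectively onto the correspondences from $\lambda$ to $\kappa$.
\end{prop}
\begin{proof}
Let $P_\nu\subseteq P_{\le\nu}$ classify a point $\Ee\dashrightarrow\dots\dashrightarrow{}^\sigma\Ee$ of $\Sht_\lambda$ together with a modification $\beta\colon\Ee\dashrightarrow\Ee'$ of type $\nu$, respectively $\le\nu$. Then $P_\nu$ is perfectly smooth over $\Sht_\lambda$, of relative dimension $d_\nu$. The chain
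\[\Ee'\overset{\beta^{-1}}{\dashrightarrow}\Ee\dashrightarrow\dots\dashrightarrow{}^\sigma\Ee\overset{{}^\sigma\beta}{\dashrightarrow}{}^\sigma\Ee'\]
defines a map $P_{\le\nu}\to\Sht_{\le\lambda\langle\nu\rangle}$, under which the preimage of the open stratum is $P_\nu$.

Consider the induced map $r\colon P_\nu\to\Hck_{\lambda\langle\nu\rangle}$. Lifting a chain with outer modifications $\beta^{-1}$ and $\beta'$ along $r$ means choosing an isomorphism $\beta'\cong{}^\sigma\beta$ in $\Hck_{\sigma\nu}$. This stack is the classifying stack of the stabilizer of a point of $\Gr_{\sigma\nu}$ in the positive loop group, which is an extension of a Levi subgroup by a connected pro-unipotent group. So $r$ is a torsor under a connected pro-smooth group.

The moduli descriptions give
\begin{equation}\label{fiber product}\Sht^\nu_{\lambda|\kappa}=P_\nu\times_{\Hck_{\lambda\langle\nu\rangle}}\bigl(\Hck_{\lambda\langle\nu\rangle}\times_{\Hck}\Hck_\kappa\bigr),\end{equation}
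and similarly with $\le\nu$ in place of $\nu$. Hence the components of $\Sht^\nu_{\lambda|\kappa}$ correspond to those of $\Gr_{\lambda\langle\nu\rangle}\times_{\Gr}\Gr_\kappa$. A component of dimension $e$ gives one of dimension $(d_\lambda+d_\nu)+(e-d_{\lambda\langle\nu\rangle})=e-d_\nu$. Since $e\le d_\nu+(d_\lambda+d_\kappa)/2$, this proves the first assertion. The last factor in \eqref{fiber product} is the stack of quadrilaterals with sides $\lambda,\nu,\kappa,\sigma\nu$, so the result is unchanged if $\lambda$ and $\kappa$ are interchanged. As $\Sht_\lambda$ and $\Sht_\kappa$ are pro-smooth and the motives on them are constant, a correspondence in either direction is a Borel--Moore class of dimension $(d_\lambda+d_\kappa)/2$. This proves (1).

For (2), the correspondences $\IL(\Theta_\nu)$ and $\IL(\Theta'_\nu)$ are supported on $P_{\le\nu}$ by Theorem \ref{local functor}. On $P_\nu$ both are positive multiples of the fundamental class, by the choice of $u_\nu$ and $R_\nu$. So the two composites in (2) are supported on $\Sht^{\le\nu}_{\lambda|\kappa}$, and it remains to compute them over the open stratum $\Sht_{\lambda\langle\nu\rangle}$. There all stacks are pro-smooth and all motives are constant, so composition in either order is the intersection product of the two cycles (cf.~\cite[\S A.2]{XZ}). One cycle is $P_\nu$. The other is pulled back from the Satake cycle $\bfa$ over $\Hck_{\lambda\langle\nu\rangle}$. Their product is the pullback of $\bfa$ along the pro-smooth map $r$, which is a positive multiple of $[\Gamma_\bfa]$.
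\end{proof}

\begin{rmk}
The same proof works $\ell$-adically. With Lemma \ref{generation}, it shows that the $\ell$-adic functor of \cite[Theorem 1.5]{vdH} is fully faithful for our groups, a question raised after that theorem. For unramified groups, compare \cite{Zhu}.
\end{rmk}

\begin{lem}\label{Haar}
Let $\lambda=\tau\in\Tt$ and $\kappa=\mu$. For every $\nu$, the matrix
\[\Bigl((-1)^{d/2}\int_{H_c\sigma}\Theta'_\nu\,\bfb^t\bfa\,\Theta_\nu\Bigr)_{\bfa,\bfb\in\IS_\nu}\]
is real, symmetric and positive definite.
\end{lem}
\begin{proof}
By \eqref{Theta}, the scalar $u_\nu^tu_\nu=\Theta'_\nu\Theta_\nu$ equals $\alpha\alpha'\dim V_\nu$. Schur orthogonality gives $\int\Theta_\nu\Theta'_\nu=\alpha\alpha'(\dim V_\nu)^{-1}\,\mathrm{id}$. Therefore
\[\int\Theta'_\nu\,\bfb^t\bfa\,\Theta_\nu=\Tr\Bigl(\bfb^t\bfa\int\Theta_\nu\Theta'_\nu\Bigr)=\frac{u_\nu^tu_\nu}{(\dim V_\nu)^2}\,\Tr(\bfb^t\bfa).\]
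By Proposition \ref{positivity}, the number $u_\nu^tu_\nu$ has sign $(-1)^{d_\nu}$, and the form $\Tr(\bfb^t\bfa)$ is definite of sign $(-1)^{d_\nu-d/2}$.
\end{proof}

\section{The intersection form on the basic locus}\label{sec:form}

We can now compute the intersection form. We first reduce to a form attached to a representation of $J$, and then move to the dual group.

\subsection{The local intersection form}\label{subsec:local form}

Let $\Cyc(Y)$ be the complex vector space with basis the components of $Y$. As these are proper, they have intersection numbers $(z\cdot z')$ on $\mathcal M$. This pairing is symmetric and $J$-invariant, and $j\mapsto(jz\cdot z')$ lies in $C_c^\infty(J)$. For a smooth unitary representation $\pi$ of $J$, put $\Cyc(Y)_\pi=(\Cyc(Y)\otimes\pi)_J$. It carries the Hermitian form
\begin{equation}\label{hpi}h_\pi(z\otimes v,z'\otimes v')=(-1)^{d/2}\int_J(jz\cdot\overline{z'})\,(jv,v')\,dj.\end{equation}
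If $K_1,K_2,\dots$ are the stabilizers of representatives for the orbits of components, then $\Cyc(Y)_\pi\cong\bigoplus_i\pi^{K_i}$. So for irreducible $\pi$ we have
\begin{equation}\label{bound}\dim\Cyc(Y)_\pi\le\dim V_\mu^{\Tate},\end{equation}
and by Lemma \ref{all tau} this space vanishes unless $\pi^{K_\tau}\neq0$ for some $\tau\in\Tt$.

For $g\in\IG'(\IA_f^p)$, let $\iota_g\colon\mathcal M\to X$ be the map given by \eqref{uniformization}. For $z\in\Cyc(Y)$ and $\phi\in\mathcal A$, put
\[[z\otimes\phi]=\int_{\IG'(\IQ)\backslash\IG'(\IA_f)}\phi(g)\,\iota_{g^p,*}(g_pz)\,dg,\]
where $K^p$ and the $K_\tau$ have volume $1$. By \eqref{uniformization}, this is an isomorphism $\Cyc(Y)_{\mathcal A}\cong\Cyc(X_{\bas})$. Decomposing $\mathcal A$ into isotypic components defines \eqref{decomp}.

\begin{lem}\label{unfold}
The isomorphism $\Cyc(Y)_{\mathcal A}\cong\Cyc(X_{\bas})$ identifies $h_{\mathcal A}$ with $\langle\,,\rangle$.
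\end{lem}
\begin{proof}
By \eqref{uniformization} we have $(\iota_{g,*}z\cdot\iota_{g',*}z')=\sum_\gamma(\gamma z\cdot z')$, where $\gamma$ runs over the elements of $\IG'(\IQ)$ with $\gamma gK^p=g'K^p$. Insert this in the double integral defining $([z\otimes\phi]\cdot\overline{[z'\otimes\phi']})$, and unfold the sum against the first variable. The result is $\int_J(jz\cdot\overline{z'})\int\phi(gj)\overline{\phi'(g)}\,dg\,dj$.
\end{proof}

\subsection{Passage to the dual group}

Fix $\tau\in\Tt$, and an $H_c$-invariant inner product $(\,,)$ on $V=V_\mu\otimes V_\tau^{-1}$. Put $\bfJ(V)=\Hom(\wt V_\tau,\wt V_\mu)$ and $\bfJ(V^*)=\Hom(\wt V_\mu,\wt V_\tau)$. These consist of functions with values in $V$ and $V^*$. Let $\bfJ_\nu(V)$ and $\bfJ_\nu(V^*)$ be the spans of the $\bfa\Theta_\nu$ and of the $\Theta'_\nu\bfa^t$, for $\bfa\in\IS_\nu$.

\begin{lem}\label{two maps}
There are linear bijections $z\colon\bfJ(V)\to\Cyc(Y)^{K_\tau}$ and $z'\colon\bfJ(V^*)\to\Cyc(Y)^{K_\tau}$, given by $\IL$ up to rescaling each $[\Gamma_\bfa]$ by a positive number, such that for $f\in\bfJ(V)$ and $f'\in\bfJ(V^*)$:
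\begin{enumerate}
\item $M(f)$ sends $\phi\in C_\tau$ to the class of $[z(f)\otimes\phi]$, and $M(f')$ is the transpose of $\phi\mapsto[z'(f')\otimes\phi]$.
\item The Satake isomorphism sends $f'f\in\bfJ$ to the function $j\mapsto(jz(f)\cdot z'(f'))$.
\end{enumerate}
\end{lem}
\begin{proof}
By Proposition \ref{leading}, $\IL$ identifies both $\bfJ(V)$ and $\bfJ(V^*)$ with the span of the components of $K_\tau\backslash Y$. The global Hecke correspondence is fibered over $\IG'(\IQ)\backslash\IG'(\IA_f)/K_\tau K^p$ with fiber $Y$, and it maps to $X$ by the $\iota_g$ \cite[proof of Corollary 9.8]{vdH}. Hence a fundamental class induces a cycle class map in one direction and its transpose in the other, as in \cite[proof of Theorem 9.15(2)]{vdH}. For the second direction one trivializes the dualizing motive of $X$ by the fundamental class of this smooth variety, which may introduce powers of $p$. They do not depend on $g$ or $K^p$ and are $J$-invariant, because the $\iota_g$ and the action of $J$ are formally \'etale and preserve the universal $p$-divisible group. This defines $z$ and $z'$ and proves (1).

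By (1) and Lemma \ref{unfold}, the two elements of the Hecke algebra in (2) act in the same way on $C_\tau$, for every $K^p$. Since $\IG'(\IQ)$ is discrete in $\IG'(\IA_f)$, any finite subset of $J/K_\tau$ injects into $\IG'(\IQ)\backslash\IG'(\IA_f)/K_\tau K^p$ for small $K^p$. So the two elements agree.
\end{proof}

We now have two antilinear bijections $\bfJ(V)\to\bfJ(V^*)$, written $f\mapsto f^\dagger$ and $f\mapsto f^*$. They are defined by
\[z'(f^\dagger)=(-1)^{d/2}\,\overline{z(f)},\qquad f^*(t)=(\,-\,,f(\theta t)).\]
Let $Q$ be the linear automorphism of $\bfJ(V)$ with $f^\dagger=(Qf)^*$. Then
\begin{equation}\label{gram}(f_2^\dagger f_1)(t)=\bigl(f_1(t),(Qf_2)(\theta t)\bigr)\qquad\text{for }t\in H\sigma.\end{equation}
Put $V_0=V^{T_H^\sigma}=V_\mu^{\Tate}\otimes V_\tau^{-1}$. Note that $f(t)\in V_0$ for $t\in T_H\sigma$.

\begin{prop}\label{constant}
For every $s_c\in T_c\sigma$ there is a positive definite operator $Q_0$ on $V_0$ such that $(Qf)(t)=Q_0f(t)$ for all $f\in\bfJ(V)$ and all $t\in As_c$.
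\end{prop}
\begin{proof}
\emph{Step 1: $Q$ acts pointwise.} By Lemma \ref{two maps}(2) and the symmetry of intersection numbers, $(f_2^\dagger f_1)^*=f_1^\dagger f_2$ in the Hecke algebra. For $t\in H_c\sigma$, this reads
\[(f_1(t),(Qf_2)(t))=((Qf_1)(t),f_2(t)).\]
Such $t$ are semisimple, so the values $f(t)$ fill out $V^{Z_H(t)}$ by Lemma \ref{evaluation}. Hence $f(t)=0$ implies $(Qf)(t)=0$, and $(Qf)(t)=Q(t)f(t)$ for a self-adjoint operator $Q(t)$ on $V^{Z_H(t)}$. It is invertible because $Q$ is surjective. In particular $Q$ is $\bfJ$-linear, and self-adjoint for the $L^2$ inner product on $H_c\sigma$.

\emph{Step 2: $Q$ preserves each $\bfJ_\nu(V)$.} By \eqref{Theta} we have $\bfJ_\nu(V)^*=\bfJ_\nu(V^*)$, and the $\bfJ_\nu(V)$ are mutually orthogonal. Proposition \ref{leading}(2) gives, for $\bfa\in\IS_\nu$, a constant $c_\bfa>0$ with
\begin{equation}\label{triangular}(\bfa\Theta_\nu)^\dagger\in(-1)^{d/2}c_\bfa\,\Theta'_\nu\bfa^t+\sum_{\nu'<\nu}\bfJ_{\nu'}(V^*).\end{equation}
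Thus $Q\bfJ_\nu(V)$ is orthogonal to $\bfJ_{\nu'}(V)$ unless $\nu'\le\nu$. By self-adjointness, it is also orthogonal to it unless $\nu\le\nu'$.

\emph{Step 3: each $Q(t)$ is positive.} By \eqref{triangular}, the Hermitian matrix $\bigl(\int(\bfb\Theta_\nu)^\dagger\,\bfa\Theta_\nu\bigr)_{\bfa,\bfb}$ is the product of the matrix of Lemma \ref{Haar} with a positive diagonal matrix. Its leading principal minors are therefore positive, so it is positive definite. By Step 2, $\int f^\dagger f\geq0$ for all $f$. Replacing $f$ by $hf$, we get
\[\int_{H_c\sigma}|h(t)|^2\,\bigl(f(t),Q(t)f(t)\bigr)\,dt\ge0\qquad\text{for all }h\in\bfJ.\]
By Peter--Weyl and averaging, $\bfJ$ is dense in the continuous class functions on $H_c\sigma$. So the continuous class function $(f(t),Q(t)f(t))$ is nonnegative. As $Q(t)$ is invertible, it is positive definite.

\emph{Step 4: $Q(t)$ is constant.} Give $H_c\rtimes\IZ/m$ a bi-invariant metric, with Laplacian $\Delta$. It acts by a scalar on each $\bfJ_\nu(V)$, so it commutes with $Q$ by Step 2. For $h\in\bfJ$, the derivative of $f\in\bfJ(V)$ along the gradient of $h$ is
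\[\partial_hf=\tfrac12\bigl(\Delta(hf)-h\Delta f-(\Delta h)f\bigr).\]
Hence $\partial_h$ preserves $\bfJ(V)$ and commutes with $Q$.

The torus $A$ contains the image of the sum of the positive coroots, so its centralizer is $T_H$. For almost all $t\in A_cs_c$, the closure of the group generated by $t^m$ contains $A_c$, and then $Z_H(t)=T_H^\sigma$. The gradient of $h$ is orthogonal to the conjugacy classes, so it is tangent to $A_cs_c$ at these points, and by continuity at all points of $A_cs_c$. By the Chevalley restriction theorem \cite[\S9.2]{vdH}, the map $As_c\to\operatorname{Spec}\bfJ$ is quasi-finite. So these gradients span the complexified tangent space of $A_cs_c$ on a dense open subset.

Choose $t_0$ in this subset with $Z_H(t_0)=T_H^\sigma$. On a small connected neighborhood $U$ of $t_0$ in $A_cs_c$, the values $f(t)$ still fill out $V_0$, so $Q(t)$ is a smooth function $U\to\End(V_0)$. The identity $\partial_h(Qf)=Q(\partial_hf)$ says that $\partial_hQ(t)=0$ on $U$. Thus $Q(t)$ equals a constant $Q_0$ on $U$. Finally, the identity $(Qf)(t)=Q_0f(t)$ extends from $U$ to $As_c$, in which $U$ is Zariski dense.
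\end{proof}

\begin{thm}\label{local theorem}
Let $\pi$ be an irreducible unitary representation of $J$ with a unit vector $v_0\in\pi^{K_\tau}$, and let $s$ be its Satake parameter. Then $f\mapsto z(f)\otimes v_0$ maps $\bfJ(V)$ onto $\Cyc(Y)_\pi$, and $z(f)\otimes v_0$ lies in the radical of $h_\pi$ if and only if $f(s)=0$. The form $h_\pi$ has $\dim V^{S,+}$ positive and $\dim V^{S,-}$ negative eigenvalues.
\end{thm}
\begin{proof}
The translates of $v_0$ span $\pi$. In $\Cyc(Y)_\pi$ we have $y\otimes jv_0=j^{-1}y\otimes v_0$, and we may average $j^{-1}y$ over $K_\tau$. This gives surjectivity. By \eqref{hpi}, Lemma \ref{two maps}(2) and \eqref{gram},
\begin{equation}\label{value}h_\pi(z(f_1)\otimes v_0,z(f_2)\otimes v_0)=(f_2^\dagger f_1)(s)=\bigl(f_1(s),(Qf_2)(\theta s)\bigr).\end{equation}

We may take $s\in T_H\sigma$. After conjugating by $T_H$, we can write $s=s_c\exp(x)$ with $s_c\in T_c\sigma$ and $x\in i\Lie A_c$. Then $\theta s=s_c\exp(-x)$. As $\pi$ is unitary, $h^*(s)=\overline{h(s)}$ for all $h\in\bfJ$. So $h(\theta s)=h(s)$, and $\theta s=wsw^{-1}$ for some $w\in H$.

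By uniqueness of elliptic and hyperbolic parts, $S$ is the centralizer of the pair $(s_c,x)$, and $w$ fixes $s_c$ and negates $x$. Hence $w$ normalizes $S$, it is unique modulo $S$, and $w^2\in S$. Write $w=w_c\exp(\xi)$ with $w_c\in H_c$ and $\xi\in i\Lie H_c$. Since $\theta(w)$ has the same properties as $w$, we get $\exp(2\xi)\in S$, and so $\exp(\xi)\in S$. We may therefore assume $w\in H_c$, so that $w$ acts on $V^S$ as a unitary involution.

Both $s$ and $\theta s$ lie in $As_c$, and $f(\theta s)=wf(s)$. Proposition \ref{constant} gives $Q_0f(s)=(Qf)(s)\in V^S$ and
\[Q_0wf(s)=(Qf)(\theta s)=wQ_0f(s).\]
By Lemma \ref{evaluation}, $Q_0$ thus preserves $V^S$ and commutes with $w$ there. So \eqref{value} is the pullback, along the surjection $f\mapsto f(s)$, of the form $(v_1,wQ_0v_2)$ on $V^S$. As $Q_0$ is positive definite, this form is positive definite on $V^{S,+}$ and negative definite on its orthogonal complement $V^{S,-}$.
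\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
As a representation of $J$, the $\pi_f$-isotypic part of $\mathcal A$ is an orthogonal sum of $n(\pi_f)$ copies of $\pi_p$, and different isotypic parts are orthogonal. So the assertions on the form follow from Lemma \ref{unfold} and Theorem \ref{local theorem}. The bound for the cycle class map holds because intersection numbers of proper cycles depend only on their classes in $\mathrm H^d_c(X,\overline\IQ_\ell(d/2))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor RZ}]
Let $y\in\Cyc(Y)$, and put $\beta(j)=(-1)^{d/2}(jy\cdot\overline y)$. For tempered $\pi$ we have $(\pi(\beta)v,v)=h_\pi(y\otimes v,y\otimes v)\ge0$ by Theorem \ref{local theorem}. The Plancherel formula then gives
\[(-1)^{d/2}(y\cdot\overline y)=\beta(1)=\int\Tr\pi(\beta)\,d\pi\ge0.\]
For almost all $K_\tau$-spherical $\pi$ we have $S=T_H^\sigma$, so that $h_\pi$ is positive definite by \eqref{bound}. If $\beta(1)=0$, it follows that $y\otimes v=0$ in $\Cyc(Y)_\pi$ for almost all $\pi$ and all $v\in\pi$. Write $y=(y_i)\in\bigoplus_iC_c(J/K_i)$. Then the functions $j\mapsto y_i(j^{-1})$ act by zero on almost all $\pi$, so $y=0$ by the Plancherel formula.
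\end{proof}

\section{Chow groups of splitting models}\label{sec:Chow}

In this last section, $X$ is assumed to be proper, hence projective. We use that $M$ takes values in motives, so that it acts on (higher) Chow groups.

\subsection{The action of Frobenius}

Let $\Phi$ be the automorphism of $\wt W$, for any representation $W$, which acts at $t\in H\sigma$ by $t^{-m}\in H$. It commutes with all morphisms, as $t^m$ centralizes $t$. Its relation with Frobenius, and the use of the Cayley--Hamilton theorem, go back to \cite{XZ,XZ2}. The use of Frobenius eigenvalues to control Chow groups is due to Soul\'e \cite{Sou}. Let $\Fr$ be the $k$-linear $q$-Frobenius of $X$.

\begin{lem}\label{Frobenius}
For all sufficiently divisible $N$, we have $M(\Phi)^N=q^{-Nd/2}(\Fr^*)^N$ on $M(\wt V_\mu)$.
\end{lem}
\begin{proof}
By \eqref{rotation}, $\Phi$ is a scalar multiple of the composite obtained by rotating every entry of the minuscule tuple $\mu$ exactly $m$ times. The composite of the corresponding partial Frobenii is the $q$-Frobenius of $\Sht_\mu$. So by Theorem \ref{local functor}(2), $\IL(\Phi)$ is a nonzero multiple of its graph, embedded in $\Sht_{\mu|\mu}$ by the $m$-th power of the Frobenius of the local shtuka.

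On abelian varieties, this quasi-isogeny is the relative $q$-Frobenius, up to a power of $p$ which depends on the conventions for Dieudonn\'e theory. Hence $M(\Phi)=c\,(\epsilon\circ\Fr)^*$, where $c\in\IC^\times$ and $\epsilon$ is the prime-to-$p$ Hecke operator of a scalar. The automorphism $\epsilon$ has finite order and commutes with $\Fr$. So $M(\Phi)^N=c^N(\Fr^*)^N$ for sufficiently divisible $N$.

To find $c$, choose $f\in\bfJ(V)$ such that $z(f)$ is nonzero and effective. The class $y=M(f)(1)$ is nonzero, as $X$ is projective. For sufficiently divisible $N$ we have $(\Fr^*)^Ny=q^{Nd/2}y$. On $\wt V_\tau$, the automorphism $\Phi$ is the function $\tau(t^{-m})$, a power of which corresponds to a central element of $J$. It therefore has finite order on $C_\tau$, and $M(\Phi)^Ny=M(f)M(\Phi)^N(1)=y$. Thus $c^N=q^{-Nd/2}$.
\end{proof}

For $s\in T_H\sigma$, let $V_\mu^{\mathrm{tors}}$ be the sum of the eigenspaces of $s^m$ in $V_\mu$ whose eigenvalues are roots of unity. It is stable under $S$.

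\begin{lem}\label{torsion part}
If $s$ is strongly general, then $V_\mu^{\mathrm{tors}}\cong\bigoplus_iV_{\tau_i}$ as representations of $S$, for some $\tau_i\in\Tt$.
\end{lem}
\begin{proof}
Let $D\subseteq A$ be the identity component of the Zariski closure of the group generated by $s^m$, and let $H_D$ be its centralizer in $H$. Then $V_\mu^{\mathrm{tors}}=V_\mu^D$ is a representation of $H_D$, and $S\subseteq H_D$. The group $H_D$ is generated by $T_H$ and a $\sigma$-stable Levi subgroup of $H_{\der}$. This Levi is standard for a suitable $\sigma$-stable base of the root system.

Fix $\tau\in\Tt$. By assumption, the weights of $V_\mu^D$ lie in $\tau+(\sigma-1)\Lambda$. No root is trivial on $A$, so no two of these weights differ by a root. Hence $V_\mu^D$ is a sum of characters of $H_D$. Let $\chi=\tau+(\sigma-1)\nu$ be one of them. Then $\alpha\mapsto\langle\nu,\alpha^\vee\rangle$ is $\sigma$-invariant on the simple roots of $H_D$.

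Since $H_{\der}$ is simply connected, there is $\nu'\in\Lambda$ which agrees with $\nu$ on the simple coroots of $H_D$ and vanishes on the other simple coroots. Then $\tau'=\tau+(\sigma-1)\nu'$ is central, so $\tau'\in\Tt$. Moreover $\chi-\tau'=(\sigma-1)\psi$, where $\psi=\nu-\nu'$ is a character of $H_D$. For $g\in S$, the elements $g$ and $\sigma(g)$ are conjugate under $T_H$. So $(\sigma-1)\psi$ is trivial on $S$, and $\chi|_S=\tau'|_S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Chow}]
Every $y\in\CH^j(X,n)$ is defined over some $\IF_{q^N}$, and then $(\Fr^*)^Ny=q^{Nj}y$ \cite{Sou,GL}. By Lemma \ref{Frobenius}, for sufficiently divisible $N$,
\begin{equation}\label{eigenvalue}M(\Phi)^Ny=q^{N(j-d/2)}y.\end{equation}

(1) The characteristic polynomial $P_N$ of $\Phi^N$ on $\wt V_\mu$ has coefficients in $\bfJ$, and $P_N(\Phi^N)=0$. So $P_N(q^{N(j-d/2)})\in\bfJ$ kills $y$. If $s$ is tempered, the roots of $P_N$ modulo $\mathfrak m$ have absolute value $1$. For $j\ne d/2$, this element therefore does not lie in $\mathfrak m$.

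(2) Put $U=\bigoplus_iV_{\tau_i}$ as in Lemma \ref{torsion part}. By Lemma \ref{evaluation}, the inclusion of $V_\mu^{\mathrm{tors}}$ and the projection onto it along the other eigenspaces lift to $a\colon\wt U\to\wt V_\mu$ and $b\colon\wt V_\mu\to\wt U$. The function $\det(ba)\in\bfJ$ takes the value $1$ at $s$, so $ba$ is invertible over $\bfJ_{\mathfrak m}$. Then $e=a(ba)^{-1}b$ is an idempotent over $\bfJ_{\mathfrak m}$.

Let $P'_N$ be the characteristic polynomial of $\Phi^N$ on the vector bundle $(1-e)\wt V_\mu$. It has coefficients in $\bfJ_{\mathfrak m}$, and $P'_N(\Phi^N)(1-e)=0$. Its value $P'_N(1)$ is a unit, since $s^m$ has no roots of unity as eigenvalues on $V_\mu/V_\mu^{\mathrm{tors}}$. By \eqref{eigenvalue}, $1-e$ kills $\CH^{d/2}(X,n)_{\mathfrak m}$. By Lemma \ref{Frobenius}, it also kills the Tate classes in $\mathrm H^d(X,\overline\IQ_\ell(d/2))_{\mathfrak m}$.

The summand cut out by $e$ is isomorphic, via $M(a)$, to the corresponding group for the constant motive $M(\wt U)$. This group vanishes for $n>0$. For $n=0$, and also for $\ell$-adic cohomology, it is $\bigoplus_i(C_{\tau_i})_{\mathfrak m}$. This equals $\bigoplus_iC_{\tau_i}[\mathfrak m]$, as the Hecke algebra acts semisimply. So $M(a)$ maps $\bigoplus_iC_{\tau_i}[\mathfrak m]$ isomorphically onto $\CH^{d/2}(X)_{\mathfrak m}$ and onto the Tate classes. This map factors through $\CH^{d/2}(X)[\mathfrak m]$, which injects into the localization. Its image is therefore all of $\CH^{d/2}(X)[\mathfrak m]$, and by Lemma \ref{two maps} it consists of cycles supported on $X_{\bas}$.

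Finally, let $0\ne y\in\CH^{d/2}(X)[\mathfrak m]$. Then $\phi=M(b_i)y\in C_{\tau_i}[\mathfrak m]$ is nonzero for some component $b_i$ of $b$. Write $b_i=f^\dagger$, with $f\colon\wt V_{\tau_i}\to\wt V_\mu$. By Lemma \ref{two maps}(1), we have $\langle y,M(f)\phi\rangle=(\phi,\phi)\ne0$, and $M(f)\phi\in\CH^{d/2}(X)[\mathfrak m]$. So the form is nondegenerate. For tempered $s$ it is semidefinite by Theorem \ref{main}, hence positive definite.
\end{proof}

\subsection{Unitary groups in two variables}

For these groups, exotic Hecke correspondences reduce the kernel of the cycle class map to the case of divisors on surfaces.

\begin{proof}[Proof of Theorem \ref{kernel}]
Each of the three conditions implies the next, so we must show that the radical of $\langle\,,\rangle$ is rationally trivial. By Theorem \ref{local theorem}, it is spanned by the cycles $[z(f)\otimes\phi]$, where $\phi\in C_\tau$ is $\pi_f$-isotypic with parameter $s$, and $f(s)=0$. Fix such $f$ and $\phi$. We need $M(f)\phi=0$ in $\CH^{d/2}(X)$.

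We have $G=\IG_m\times\prod_{v\mid p}\Res_{F_v^+/\IQ_p}\GL_2$, and $\sigma$ cyclically permutes the factors $\GL_2$ of $H$ which belong to a given $v$. So $H\sigma/H$ is the adjoint quotient stack of $H^\sigma=\IG_m\times\prod_v\GL_2$, and we view $f$ as an equivariant function on $H^\sigma$. As a representation of $H^\sigma$ we have $V=\bigotimes_v\mathfrak{gl}_2^{\otimes r_v}$. Here $2r_v$ is the number of real places of signature $(1,1)$ attached to $v$; it is even because the basic element is very special.

For each $v$ with $r_v>0$ we construct a surface. Keep two places of signature $(1,1)$ attached to $v$. Group all other places of signature $(1,1)$ into pairs attached to the same $p$-adic place, and change the signatures in each pair to $(2,0)$ and $(0,2)$. This changes the discriminant at an even number of real places. By the classification of Hermitian forms \cite[Chapter 10]{Sch}, there is a PEL datum with these signatures which agrees with the given one over $\IA_f$. Its cocharacter $\mu_v$ agrees with $\mu$ on $Z(\widehat G)^{\Gamma_{\IQ_p}}$, so Theorem \ref{global functor} applies.

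The special fiber $X_v$ of its splitting model is a smooth surface. It is proper: either $X_v=X$, or the group has a compact factor at infinity and \cite{MP} applies. Since $V_{\mu_v}\otimes V_\tau^{-1}$ restricts to the adjoint representation of the $v$-th factor of $H^\sigma$, we have the morphism
\[\eta_v\colon\wt V_\tau\to\wt V_{\mu_v},\qquad\eta_v(g)=g_v-\tfrac12\Tr(g_v).\]

Let $\Sigma$ be the set of $v$ such that $r_v>0$ and $s_v$ is scalar. If $r_v=0$, then $f$ depends only on the characteristic polynomial of $g_v$, so we may replace this factor $\GL_2$ by its space of characteristic polynomials. After this, the ideal of the conjugacy class of $s$ is generated by $\mathfrak m$ and the matrix entries of the $\eta_v$, for $v\in\Sigma$. Indeed, a regular semisimple class of $\GL_2$ is a reduced fiber of the characteristic polynomial. As $f$ vanishes on the class of $s$, and taking invariants is exact, we find
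\[f\equiv\sum_{v\in\Sigma}f_v\circ\eta_v\pmod{\mathfrak m\,\bfJ(V)}\qquad\text{for some }f_v\colon\wt V_{\mu_v}\to\wt V_\mu.\]
Hence $M(f)\phi=\sum_{v\in\Sigma}M(f_v)D_v$, where $D_v=M(\eta_v)\phi\in\CH^1(X_v)$.

It remains to show that $D_v=0$ for $v\in\Sigma$. As $\eta_v(s)=0$, Theorem \ref{local theorem} for $X_v$ gives $(D_v\cdot\overline{D_v})=0$. The trivial representation has a regular parameter, and its element $w$ has the eigenvalue $-1$ on the diagonal matrices in $\mathfrak{gl}_2$. By Theorem \ref{main}, it contributes a divisor $E$ on $X_v$ with $(E\cdot\overline E)>0$. Since $s_v$ is scalar, $\pi_f$ is not trivial, so $(D_v\cdot\overline E)=0$. The Hodge index theorem for surfaces now shows that $D_v$ is numerically trivial. Over $\overline\IF_p$, numerically trivial divisor classes are torsion, so $D_v=0$.
\end{proof}

\end{document}
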